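\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Gs}{\mathcal{G}_s(\lambda,\Lambda)}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\pv}{p.v.}
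\DeclareMathOperator{\dist}{dist}

\begin{document}
\allowdisplaybreaks
\title{Optimal boundary regularity for nonlocal kinetic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal boundary regularity for $\partial_tf+v\cdot\nabla_xf+Lf=F$ with in-flow boundary conditions, where $L$ is a symmetric L\'evy operator of order $2s$ in the velocity. Sharp estimates were previously available for second order diffusion. For the fractional Laplacian and all other stable operators, solutions are $C^{s/(1+s)}$ in every $C^{1,1}$ domain if $s>1/2$, and in convex ones for every $s$. For $s=1/2$ the exponent is an explicit function of the curvature, and for $s<1/2$ continuity fails in nonconvex domains. We also characterize the inhomogeneous kernels for which the exponent $s/(1+s)$ persists. It can fail for kernels comparable to that of the fractional Laplacian.
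\end{abstract}

\maketitle

\section{Introduction}

Kinetic equations with nonlocal diffusion,
\begin{equation}\label{eq:main}
\cL f:=\partial_tf+v\cdot\nabla_xf+Lf=F,\qquad Lf(v)=\pv\int_{\R^d}\big(f(v)-f(v+y)\big)K(\mathrm{d}y),
\end{equation}
with $K$ a symmetric L\'evy measure, are the linear model for the Boltzmann equation without angular cutoff. The basic example is the fractional Kolmogorov equation, where $L=(-\Delta_v)^s$ and $s\in(0,1)$. We write $L\in\Gs$ if the symbol $\cA(\xi)=\int(1-\cos y\cdot\xi)K(\mathrm{d}y)$ satisfies
\begin{equation}\label{eq:ell}
\lambda|\xi|^{2s}\le\cA(\xi)\le\Lambda|\xi|^{2s},\qquad 0<\lambda\le\Lambda;
\end{equation}
see \cite[Chapter 2]{FeRo24}. We call $L$ stable if, in addition, $\cA$ is homogeneous.

The \emph{interior} theory for such equations was developed by Imbert and Silvestre \cite{ImSi20a,ImSi21}. It underlies their conditional regularity theorem for periodic solutions of the Boltzmann equation \cite{ImSi22}. The extension of this program to domains is among the open problems of the survey \cite{ImSi20b}; see also \cite{Den23} for the non-cutoff equation in domains.

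The \emph{boundary} theory depends on the direction of the velocity. If $x$ ranges over a domain $\Omega$ with outer unit normal $n$, the boundary splits into
\[
\Sigma_\pm=\{(t,x,v):x\in\partial\Omega,\ \pm v\cdot n(x)>0\},\qquad \Sigma_0=\{(t,x,v):x\in\partial\Omega,\ v\cdot n(x)=0\}.
\]
Data are prescribed only on the incoming part,
\begin{equation}\label{eq:inflow}
f=g\quad\text{on }\Sigma_-,
\end{equation}
and singularities form on the grazing set $\Sigma_0$.

For second order diffusion, H\"older continuity up to $\Sigma_0$ was proved in \cite{HJV14,Sil22,Zhu24}. Recently, Kim and Weidner \cite{KiWe26a} showed that weak solutions are $C^{1/2}$ in every smooth domain, which is optimal; a priori estimates of this order are due to Zhu \cite{Zhu25}. Finer results and other boundary conditions can be found in \cite{RoWe25,KiWe26b,KiWe26c}. The in-flow theory rests on an explicit solution on the half line, obtained from an ODE. At the opposite end, for the Boltzmann equation with cutoff, there is no diffusion and the geometry decides: continuity propagates in strictly convex domains \cite{Guo10}, but not in nonconvex ones \cite{Kim11}.

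For $s\in(0,1)$ we are not aware of any sharp boundary regularity theorem. The closest result is probabilistic. Profeta and Simon \cite{PrSi15} found the order of the probability that the integral of a one-dimensional stable process keeps its sign for a long time. Their computation uses exact self-similarity, which is lost for a curved boundary or an inhomogeneous kernel. This leaves the following question:
\[
\textit{What is the optimal regularity up to the boundary of solutions to \eqref{eq:main}--\eqref{eq:inflow}?}
\]

\subsection{Main results}

We answer it by adapting the method with which Grube and Ros-Oton \cite{GrRo26} proved $C^s$ boundary regularity for the elliptic equation $Lu=F$.

Below, $Q_r(z_0)$ is the kinetic cylinder around $z_0=(t_0,x_0,v_0)$, and $Q^\Omega_r(z_0)$ is its part where $x\in\Omega$. The spaces $C^\gamma$ are kinetic H\"older spaces, with exponent $\gamma$ in $v$ and $\gamma/(1+2s)$ in $x$. A $C^{1,1}$ domain is one that satisfies the interior and exterior ball conditions with some radius $r_\Omega\in(0,\infty]$. Weak solutions are bounded distributional solutions; see Section~\ref{sec:prelim}. We fix once and for all
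\[
\frac{s}{1+s}<\beta<\min\{1,2s\}.
\]

\begin{theorem}\label{thm:stable}
Let $L\in\Gs$ be stable and let $\Omega\subset\R^d$ be a $C^{1,1}$ domain. Assume that $s>1/2$, or that $\Omega$ is convex. Let $f$ be a weak solution of \eqref{eq:main}--\eqref{eq:inflow} in $Q_2(z_0)$. Then, with $\gamma=\frac{s}{1+s}$,
\begin{equation}\label{eq:estimate}
[f]_{C^\gamma(Q_1^\Omega(z_0))}\le C\big(\|f\|_{L^\infty}+\|F\|_{L^\infty}+\|g\|_{C^\beta}\big).
\end{equation}
The constant depends only on $d,s,\beta,\lambda,\Lambda$ and, if $\Omega$ is not convex, on an upper bound for $(1+|v_0|)^2/r_\Omega$.

Furthermore, let $s>1/2$ or let $\Omega$ be a half space. If $z_0\in\Sigma_0$, $f\ge0$, $F\ge1$ and $g=0$, then for some $c>0$
\[
\sup_{Q_r^\Omega(z_0)}f\ge c\,r^{\frac{s}{1+s}}\qquad\text{for all }r\in(0,1).
\]
\end{theorem}

Solutions as in the last statement always exist, so the exponent is optimal. As $s\to1$ it tends to the exponent $1/2$ of \cite{KiWe26a}.

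The restriction $s>1/2$ for nonconvex domains is necessary. Let $\delta$ be the signed distance to $\partial\Omega$, positive in $\Omega$. For $z_0\in\Sigma_0$ set
\[
\kappa(z_0):=-D^2\delta(x_0)v_0\cdot v_0.
\]
This is the second fundamental form evaluated at $v_0$. It is nonnegative for convex domains.

\begin{theorem}\label{thm:curv}
Let $L\in\Gs$, let $\Omega$ be a bounded $C^2$ domain and $z_0\in\Sigma_0$. Let $f$ be a weak solution of \eqref{eq:main}--\eqref{eq:inflow} in $Q_2(z_0)$ with $g=0$.
\begin{enumerate}
\item[(i)] Let $s=1/2$, let $L$ be stable, and set
\[
\gamma(z_0):=\frac{\pi+2\vartheta}{3\pi-2\vartheta}\in(0,1),\qquad \vartheta:=\arctan\frac{\kappa(z_0)}{\cA(n(x_0))}.
\]
For every $0<\gamma<\gamma(z_0)$ there is $R>0$ with $f\in C^\gamma(Q_R^\Omega(z_0))$. If $f\ge0$ and $F\ge1$, this fails for every $\gamma>\gamma(z_0)$.
\item[(ii)] Let $s<1/2$ and $\kappa(z_0)<0$. If $f\ge0$ and $F\ge1$, then $f$ has no limit at $z_0$ from within the domain.
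\end{enumerate}
\end{theorem}

For elliptic equations the boundary exponent is the same for all $L\in\Gs$ \cite{RoWe24,GrRo26}. This is false for kinetic equations. The loss is measured by the oscillation of the symbol across scales. For $\nu\in S^{d-1}$ and $r\in[0,1)$, let
\[
h_\nu(a):=\log\Big(e^{-(1+2s)a}\int_0^{e^a}\cA(\xi\nu)\d\xi\Big),\qquad
\cD_\nu(r):=\iint_{\substack{0<a,a'<\log(1/r)\\ |a-a'|<1}}\frac{|h_\nu(a)-h_\nu(a')|^2}{|a-a'|^2}\d a\d a'.
\]
The function $h_\nu$ is bounded and Lipschitz, and it is constant if $L$ is stable.

\begin{theorem}\label{thm:general}
Let $L\in\Gs$, let $\Omega$ be a $C^{1,1}$ domain, and let $f$ be a weak solution of \eqref{eq:main}--\eqref{eq:inflow} in $Q_2(z_0)$.
\begin{enumerate}
\item[(i)] If $s\ge1/2$ or $\Omega$ is convex, then \eqref{eq:estimate} holds for some $\gamma>0$, which depends on the same quantities as $C$.
\item[(ii)] If $s>1/2$ or $\Omega$ is convex, and
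\begin{equation}\label{eq:D}
\sup_{\nu\in S^{d-1}}\cD_\nu(0)<\infty,
\end{equation}
then \eqref{eq:estimate} holds for $\gamma=\frac{s}{1+s}$, with $C$ depending also on this supremum.
\item[(iii)] Let $s>1/2$ or let $\Omega$ be a half space. If $z_0\in\Sigma_0$, $\nu=-n(x_0)$, $f\ge0$, $F\ge1$ and $g=0$, then there are $c,C>0$ with
\[
c\,r^{\frac{s}{1+s}}e^{c\,\cD_\nu(r)}\le\sup_{Q^\Omega_r(z_0)}f\le C\,r^{\frac{s}{1+s}}e^{C\,\cD_\nu(r)}\qquad\text{for all }r\in(0,1).
\]
\end{enumerate}
In particular, for $s>1/2$ and bounded $\Omega$, all solutions with $g=0$ are locally $C^{s/(1+s)}$ up to the boundary if and only if \eqref{eq:D} holds.
\end{theorem}

For the kernel $(2+\cos\log|y|)|y|^{-d-2s}$, the best exponent is strictly smaller than $s/(1+s)$; see Example~\ref{ex:log}.

Our results concern translation invariant operators and in-flow conditions. We do not treat the Boltzmann operator itself or reflecting boundaries. For $s<1/2$ we show that $s/(1+s)$ is optimal in the class of convex domains, but not in each of them.

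\subsection{Strategy of the proofs}

\subsubsection{The half line}
The key idea of \cite{GrRo26} is to identify a solution on the half line through its Fourier transform. The equation and the exterior condition give two holomorphic functions on opposite half planes. A Wiener--Hopf factorization of the symbol glues them into one function on $\C\setminus\{0\}$, and Liouville's theorem shows that this function is a multiple of $1/\xi$.

We follow this scheme for $w+v\partial_xw+Lw=0$ in $\{x>0\}$. The Fourier transform in $v$ gives
\[
i\partial_x\partial_\xi\hat w+\Psi'(\xi)\hat w=0,\qquad\Psi(\xi):=\int_0^\xi(1+\cA).
\]
The in-flow condition makes $\hat w(0,\cdot)$ holomorphic in the upper half plane of $\xi$. In the variable $\eta=\Psi(\xi)$ the equation has constant coefficients, and boundedness as $x\to\infty$ makes the same function holomorphic in the lower half plane of $\eta$. The symbol thus enters as a change of variables, and the factorization must be one under composition, $\Psi=\Phi_-^{-1}\circ\Phi_+$. This is a conformal welding, the classical tool for boundary value problems with a shift \cite{Lit00}. Liouville's theorem now gives $\hat w(0,\cdot)=c/\Phi_+$. We estimate the growth of $\Phi_+$ by the length--area method, and this is where $\cD_\nu$ appears.

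\subsubsection{Curved boundaries}
A particle that moves tangentially to $\partial\Omega$ feels the curvature as a force of size $\kappa(z_0)$ towards the wall. We use this to trap its exit time, path by path, between the exit times of two half line problems with operators $L-\kappa_\pm\partial_v$. No barrier has to be adapted to the domain.

The drift bends the line $\Psi(\R)$ into a curve. For $s>1/2$ we show that this changes $|\Phi_+|$ by a bounded factor, so no $\eps$ is lost in the exponent. For $s=1/2$ the drift changes the exponent, and for $s<1/2$ it dominates the diffusion.

Finally, under the assumptions of our regularity results, a path that leaves $\Omega$ away from $\Sigma_0$ cannot return at once. Hence $f$ is there the restriction of a solution in a full cylinder, and one interior estimate covers both $\Sigma_+$ and $\Sigma_-$.

\subsection{Outline}
Section~\ref{sec:prelim} contains the definitions, an interior estimate and a representation formula. Section~\ref{sec:half} treats the half line. We prove the regularity estimates in Section~\ref{sec:upper}. The lower bounds in Section~\ref{sec:hopf} complete the proofs of Theorems~\ref{thm:stable} and~\ref{thm:general}. Theorem~\ref{thm:curv} is proved in Section~\ref{sec:curv}.

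\section{Preliminaries}\label{sec:prelim}

Constants $c,C$ may always depend on $d,s,\lambda,\Lambda$. We write $a\asymp b$ for $ca\le b\le Ca$. On $\R^{1+2d}$ we use the group law, dilations and gauge
\begin{gather*}
z\circ z'=(t+t',\,x+x'+t'v,\,v+v'),\qquad S_rz=(r^{2s}t,\,r^{1+2s}x,\,rv),\\
\|z\|=\max\{|t|^{\frac1{2s}},|x|^{\frac1{1+2s}},|v|\}.
\end{gather*}
They satisfy $\|z\circ z'\|\le C(\|z\|+\|z'\|)$ and $\|z^{-1}\|\le C\|z\|$. We set $Q_r(z)=\{z':\|z^{-1}\circ z'\|<r\}$, $Q_r=Q_r(0)$, and
\[
[f]_{C^\gamma(E)}=\sup_{z,z'\in E}\frac{|f(z)-f(z')|}{\|z^{-1}\circ z'\|^\gamma},\qquad \|g\|_{C^\beta}=\|g\|_{L^\infty(\R^{1+2d})}+[g]_{C^\beta(\R^{1+2d})}.
\]
The operator $\cL$ commutes with left translations. The dilation $S_r$ replaces $\cA$ by $r^{2s}\cA(\cdot/r)$, which preserves \eqref{eq:ell}. Averaging $\cA$ over $B_{1/R}$ gives
\begin{equation}\label{eq:K}
\int\min\{1,|y|^2/R^2\}K(\mathrm{d}y)\le CR^{-2s}\qquad\text{for all }R>0.
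\end{equation}
From now on $\Omega$ is a $C^{1,1}$ domain. Then $|D^2\delta|\le2/r_\Omega$ in $\{|\delta|<r_\Omega/2\}$, and $\nabla\delta=-n$ on $\partial\Omega$. We extend $f$ and $F$ by zero for $x\notin\Omega$. Conditions such as $F\ge1$ refer to $x\in\Omega$.

\begin{definition}
Let $O\subset\R^{1+2d}$ be open, let $F$ be bounded and let $g$ be bounded and continuous. A function $f\in L^\infty(\R\times\Omega\times\R^d)$ is a weak solution of \eqref{eq:main}--\eqref{eq:inflow} in $O$ if
\[
\int f\,(-\partial_t-v\cdot\nabla_x+L)\phi=\int F\phi+\int_{\Sigma_-}g\,\phi\,|v\cdot n|\qquad\text{for all }\phi\in C_c^\infty\big(O\setminus(\Sigma_+\cup\Sigma_0)\big).
\]
\end{definition}

\begin{lemma}\label{lem:exist}
In every slab $\{a<t<b\}$ there is a weak solution with $|f|\le\|g\|_{L^\infty}+(b-a)\|F\|_{L^\infty}$, which is nonnegative if $F,g\ge0$.
\end{lemma}

\begin{proof}
Replace $K$ by the finite measure $K_j=\1_{\{|y|>1/j\}}K$. The equation becomes
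\[
(\partial_t+v\cdot\nabla_x+K_j(\R^d))f_j=K_j*_vf_j+F.
\]
With zero initial data it is solved by iteration along characteristics, and the iteration preserves the bound and the sign. For each test function $L_j\phi\to L\phi$ in $L^1$. So any weak-$*$ limit of $f_j$ is a weak solution.
\end{proof}

Let $U_\tau$ be the L\'evy process with $\E e^{i\xi\cdot U_\tau}=e^{-\tau\cA(\xi)}$; we refer to \cite{Ber96} for standard facts about it. Set $I_\tau=\int_0^\tau U$ and $U_\tau^*=\sup_{[0,\tau]}|U|$. The backward path from $z=(t,x,v)$ is
\[
Z_\tau=(t-\tau,X_\tau,V_\tau):=(t-\tau,\ x-\tau v-I_\tau,\ v+U_\tau).
\]
Its generator is $-\cL$, and we write $P_\tau u(z)=\E u(Z_\tau)$. We denote by $\sigma_O$ the exit time of $Z$ from an open set $O$, and by $T$ the exit time of $X$ from $\Omega$.

\begin{lemma}\label{lem:process}
Let $L\in\Gs$ and $0<\gamma<\min\{1,2s\}$.
\begin{enumerate}
\item[(i)] $\P(|U_S|\ge R)\le CR^{-2s}\,\E S$ for bounded stopping times $S$. In particular, $\P(U^*_\tau\ge R)\le C\tau R^{-2s}$.
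\item[(ii)] Let $\rho=\tau^{1/(2s)}$. The pair $(I_\tau,U_\tau)$ has a smooth density $p_\tau(y,w)\le C\rho^{-(2+2s)d}$, and
\[
\iint\big(p_\tau+\rho^{1+2s}|\nabla_yp_\tau|+\rho|\nabla_wp_\tau|\big)\Big(1+\frac{|y|}{\rho^{1+2s}}+\frac{|w|}{\rho}\Big)^\gamma\d y\d w\le C(\gamma).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\chi$ be smooth with $0\le\chi\le1$, $\chi(0)=0$ and $\chi=1$ outside $B_1$. By \eqref{eq:K}, $|L[\chi(\cdot/R)]|\le CR^{-2s}$. Now apply Dynkin's formula.

(ii) By scaling we may take $\tau=1$. As in \cite{SSW12}, we split $U$ into independent parts with jumps smaller and larger than $1$. The symbol $\cA_1$ of the first part is smooth, its derivatives grow at most linearly, and $\cA_1\ge\lambda|\xi|^{2s}-C$. Therefore the characteristic function $\exp(-\int_0^1\cA_1(\xi+ak)\d a)$ of the corresponding pair is bounded in the Schwartz class in $(k,\xi)$, and so is the density. The second part is a compound Poisson process, and its pair has a bounded moment of order $\gamma$ by \eqref{eq:K}. Convolving the two laws gives the claim.
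\end{proof}

We need the interior estimate for functions that are only known to satisfy a mean value formula.

\begin{lemma}\label{lem:interior}
Let $0<\gamma<\min\{1,2s\}$ and $\sigma=\sigma_{Q_1}$. Let $u,F$ be Borel functions with $|F|\le1$, $|u|\le(1+|v|)^\gamma$ outside $Q_1$, and
\[
u(z)=\E\Big[u(Z_\sigma)+\int_0^\sigma F(Z_\tau)\d\tau\Big]\qquad\text{for }z\in Q_1.
\]
Then $[u]_{C^\gamma(Q_{1/4})}\le C(\gamma)$.
\end{lemma}

\begin{proof}
Since $\sigma\le2$, Lemma~\ref{lem:process}(i) gives $|u|+|P_\tau u|\le C(1+|v|)^\gamma$ everywhere, for $\tau\le1$. Let $\tau_0=\tau_0(s)$ be small, $\tau\le\tau_0$ and $\rho=\tau^{1/(2s)}$. For a path from $Q_{3/4}$, the event $\sigma\le\tau$ forces $U^*_\tau\ge1/4$. By the strong Markov property,
\begin{equation}\label{eq:star}
|u-P_\tau u|\le\tau+C\,\E\big[(1+U_\tau^*)^\gamma;\,U^*_\tau\ge\tfrac14\big]\le C\tau\qquad\text{in }Q_{3/4}.
\end{equation}
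Let $z\in Q_{1/2}$. The point $z'=(t-\tau,x-\tau v-y,v+w)$ lies in $Q_{3/4}$ unless $|y|+|w|\ge c$. In both cases
\[
|(u-P_\tau u)(z')|\le C\rho^\gamma\Big(1+\frac{|y|}{\rho^{1+2s}}+\frac{|w|}\rho\Big)^\gamma.
\]
By Lemma~\ref{lem:process}(ii), the function $u_\tau:=P_\tau(u-P_\tau u)=P_\tau u-P_{2\tau}u$ satisfies
\[
|u_\tau|+\rho^{1+2s}|\nabla_xu_\tau|+\rho|\nabla_vu_\tau|\le C\rho^\gamma\qquad\text{in }Q_{1/2},
\]
and $P_{\tau_0}u$ is Lipschitz in $(x,v)$ there. By \eqref{eq:star}, $u=P_{\tau_0}u+\sum_{j\ge1}u_{2^{-j}\tau_0}$ in $Q_{1/2}$. For two points of $Q_{1/2}$ with equal time and distance $r$, we use the bound on $u_\tau$ when $\rho\le r$ and the gradient bounds when $\rho>r$. Since $\gamma<1$, this gives
\begin{equation}\label{eq:sametime}
|u(t,x,v)-u(t,x',v')|\le C\big(|x-x'|^{\frac1{1+2s}}+|v-v'|\big)^\gamma.
\end{equation}
If the first point lies in $Q_{1/3}$, the growth bound extends \eqref{eq:sametime} to all $(x',v')$. So, for $z\in Q_{1/4}$,
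\[
|u(z)-u(t-\tau,x-\tau v,v)|\le C\tau+C\,\E\big(|I_\tau|^{\frac1{1+2s}}+|U_\tau|\big)^\gamma\le C\rho^\gamma.
\]
Together with \eqref{eq:sametime}, this proves the lemma.
\end{proof}

\begin{proposition}\label{prop:repr}
Let $f$ be a weak solution in $O$ with $g=0$. Then $f$ has a bounded Borel representative that vanishes for $x\notin\Omega$ and is continuous in $O\setminus(\Sigma_+\cup\Sigma_0)$. If $z\in O'\Subset O$, $x\in\Omega$, and $\sigma\le\sigma_{O'}$ is a stopping time, then
\begin{equation}\label{eq:repr}
f(z)=\E\Big[f(Z_\sigma)\1_{\{\sigma<T\}}+\int_0^{\sigma\wedge T}F(Z_\tau)\d\tau\Big].
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1.} In the open set $O_0=O\setminus(\Sigma_+\cup\Sigma_0)$ we have $\cL f=F$ in distributions. Let $f_\eps(z)=\int\chi_\eps(z')f(z'\circ z)\d z'$ with a standard mollifier $\chi_\eps$, and define $F_\eps$ in the same way. Then $f_\eps$ is smooth and bounded, and $\cL f_\eps=F_\eps$ on each compact subset of $O_0$ for small $\eps$. For $z\in O''\Subset O_0$ and stopping times $S\le\sigma_{O''}$, Dynkin's formula gives
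\begin{equation}\label{eq:dynkin}
f_\eps(z)=\E\Big[f_\eps(Z_S)+\int_0^SF_\eps(Z_\tau)\d\tau\Big].
\end{equation}
By Lemma~\ref{lem:interior}, the $f_\eps$ are locally equicontinuous in $O_0$. Hence $f$ is continuous there, and in particular $f=0$ on $\Sigma_-\cap O$.

Along a subsequence, $f_\eps\to f$ and $F_\eps\to F$ outside a null set $E$. Since $(X_\tau,V_\tau)$ has a density, the path spends no time in $E$. The expected number of its jumps that land in $E$ is $\iint\P(Z_\tau+(0,0,y)\in E)\d\tau\,K(\mathrm{d}y)=0$. If there is no jump at time $S$, then $Z_S\in\overline{O''}$, where $f_\eps\to f$ uniformly. Thus \eqref{eq:dynkin} holds for $f$ and $F$.

\textit{Step 2.} We show that a path with $x\in\Omega$ almost surely never hits $\Sigma_0$. Let $S>0$ be the hitting time, and let $q=\P(1/m\le S\le m,\ U_S^*\le m)$ for a fixed $m$. For small $r$, Lemma~\ref{lem:process}(i) shows that $|U-U_S|\le r$ on $[S,S+r^2]$ with conditional probability at least $1/2$. In that case $(X,V)$ stays during this time in the set
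\[
\{|x|+|v|\le C,\ |v\cdot\nabla\delta(x)|\le Cr,\ |\delta(x)|\le Cr^3\},
\]
which has measure at most $Cr^4$. The density of $(X_\tau,V_\tau)$ is bounded for $\tau\ge1/m$. Computing the expected time spent in this set during $[1/m,m+1]$, we find $qr^2/2\le Cr^4$ with $C$ independent of $r$. So $q=0$.

\textit{Step 3.} Since $X$ is continuous, $T$ is predictable, and so $U$ almost surely does not jump at $T$. On $\{T<\infty\}$ the left derivative of $\delta(X_\tau)$ at $T$ is therefore $V_T\cdot n(X_T)\le0$. By Step 2, $Z_T\in\Sigma_-$. It follows that the path up to time $\sigma\wedge T$ has positive distance from $\Sigma_+\cup\Sigma_0$. Let $O_j=O'\cap\{\dist(\cdot,\Sigma_+\cup\Sigma_0)>1/j\}$. We apply Step 1 with $S=\sigma\wedge T\wedge\sigma_{O_j}$, which equals $\sigma\wedge T$ for large $j$, and let $j\to\infty$.
\end{proof}

\section{The half line}\label{sec:half}

In this section we fix $\nu\in S^{d-1}$ and a drift $\kappa\in\R$, with $\kappa=0$ if $s<1/2$. Constants may depend on an upper bound for $|\kappa|$. Let
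\[
U^\kappa_\tau=U_\tau\cdot\nu+\kappa\tau,\qquad I^\kappa_\tau=\int_0^\tau U^\kappa,\qquad T_\kappa(x,r)=\inf\{\tau>0:\ x+r\tau-I^\kappa_\tau<0\}.
\]
The process $U^\kappa$ has symbol $\cA(\xi\nu)-i\kappa\xi$. Let $\be$ be an independent exponential time of mean $1$. For $x\ge0$ we set
\[
M_x=\sup_{0<\tau\le\be}\frac{I^\kappa_\tau-x}{\tau},\qquad b(x,r)=\P(M_x\le r)=\P\big(T_\kappa(x,r)\ge\be\big)\asymp\E[T_\kappa(x,r)\wedge1].
\]
The function $b$ is nondecreasing in both variables, and $M_0\ge0$. Our aim is to estimate
\[
W_{\nu,\kappa}(r):=b(0,r),
\]
which will be the rate of decay of solutions at the grazing set.

We begin with the factorization. Let
\[
\Psi(\xi)=\int_0^\xi\big(1+\cA(a\nu)-i\kappa a\big)\d a,\qquad\text{so that}\qquad \Re\Psi'\asymp|\Psi'|\asymp(1+|\xi|)^{2s}.
\]
Then $\Gamma=\Psi(\R)$ is a Lipschitz graph over the real axis. We orient it from left to right and write $D_+$ and $D_-$ for the domains above and below it. Let $\varrho(\xi)=\xi(1+|\xi|)^{2s}$ for $\xi\in\C$. On $\R$, the map $B=\Psi\circ\varrho^{-1}$ satisfies $\Re B'\asymp|B'|\asymp1$. So $B(a+ia'):=B(a)+ia'$ is a bi-Lipschitz map of $\C$. Hence $\tilde\Psi=B\circ\varrho$ is a quasiconformal extension of $\Psi$. It maps the half planes $\C_\pm$ onto $D_\pm$, and $|\tilde\Psi|\asymp|\varrho|$.

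We use the following classical facts \cite[Chapters 3 and 5]{AIM09}.
\begin{itemize}
\item If $\|\mu\|_{L^\infty}\le k<1$, there is a unique quasiconformal map $\Phi$ of $\C$ with Beltrami coefficient $\mu$ that fixes $0$ and $i$. For fixed $k$, almost everywhere convergence of $\mu$ implies locally uniform convergence of $\Phi$.
\item This map satisfies $|\Phi(\xi)|\le C(k)|\Phi(\xi')|$ whenever $|\xi|\le2|\xi'|$.
\item Composition with $\Phi^{\pm1}$ preserves continuous $W^{1,2}_{\rm loc}$ functions, and the chain rule and the change of variables formula hold.
\end{itemize}
We take $\mu=0$ in $\C_+$ and $\mu$ equal to the Beltrami coefficient of $\tilde\Psi$ in $\C_-$. Then $\Phi_+:=\Phi$ is conformal in $\C_+$, $\Phi_-:=\Phi\circ\tilde\Psi^{-1}$ is conformal in $D_-$, and
\begin{equation}\label{eq:weld}
\Phi_+=\Phi_-\circ\Psi\qquad\text{on }\R.
\end{equation}

The next proof follows the gluing argument used for the Liouville theorem in \cite[Section 3]{GrRo26}, with \eqref{eq:weld} in place of the Wiener--Hopf factorization.

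\begin{lemma}\label{lem:liouville}
Let $G(\xi)=\E e^{i\xi M_0}$. Then $G(\xi)=G(i)\,\xi/\Phi(\xi)$ for $\xi\in\C_+$.
\end{lemma}

\begin{proof}
We may assume that $K$ has compact support. Indeed, if we discard the jumps larger than $j$, then $\Psi'$ converges uniformly as $j\to\infty$, and so does $\mu$. Moreover, $M_0$ is unchanged with probability tending to one. With this assumption $\Psi$ is entire, its derivatives grow polynomially on $\R$, and $\E M_0<\infty$.

\textit{Step 1. The equation.} Let $w(x,v)=\E e^{-T_\kappa(x,-v)}$, which equals $\P(v>-M_x)$ for $x>0$. Let $-L_\kappa$ be the generator of $U^\kappa$. On compact subsets of $\{x>0\}$, Lemma~\ref{lem:process}(i) gives $\P(T_\kappa\le\tau)\le\P(U_\tau^*\ge c/\tau)=o(\tau)$. By the Markov property,
\[
w(x,v)=e^{-\tau}\,\E\,w(x-\tau v-I_\tau^\kappa,\,v+U_\tau^\kappa)+o(\tau)
\]
uniformly on such sets. Hence $w+v\partial_xw+L_\kappa w=0$ in distributions in $\{x>0\}$. Since $w$ is bounded, test functions may be of Schwartz class in $v$.

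\textit{Step 2. A conserved flux.} Fix $\zeta\in D_+$. The curve $\Gamma$ avoids a neighborhood of $\zeta$ and a vertical cone above it. Therefore
\[
\omega:=2\sqrt{ix(\Psi(\xi)-\zeta)}\qquad(x>0,\ \xi\in\R)
\]
satisfies $|\arg\omega|\le\frac\pi2-c$ and $|\omega|^2\ge c_\zeta\,x(1+|\xi|)^{1+2s}$. Let $\mathsf K_0,\mathsf K_1$ be the modified Bessel functions. They satisfy $\mathsf K_0'=-\mathsf K_1$ and $(\omega\mathsf K_1)'=-\omega\mathsf K_0$. In our sector they decay exponentially, and $\omega\mathsf K_1(\omega)\to1$ as $\omega\to0$. Thus $\varphi=2\mathsf K_0(\omega)$ is a Schwartz function of $\xi$, with
\[
\psi_x(\xi):=-\partial_\xi\varphi=\omega\mathsf K_1(\omega)\frac{\Psi'(\xi)}{\Psi(\xi)-\zeta},\qquad\partial_x\partial_\xi\varphi=i\Psi'\varphi.
\]
Let $\theta(x,v)=\int\varphi\,e^{-iv\xi}\d\xi$. Integration by parts gives
\[
v\theta=i\int\psi_x\,e^{-iv\xi}\d\xi,\qquad v\partial_x\theta=\int\Psi'\varphi\,e^{-iv\xi}\d\xi=(1+L_\kappa^*)\theta,
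\]
where $L^*_\kappa$ is the transpose of $L_\kappa$. Testing the equation with $\chi(x)\theta$ for $\chi\in C_c^\infty(0,\infty)$ shows that $\int vw\theta\d v$ does not depend on $x$.

Let $G_x(\xi)=\E e^{i\xi M_x}$. From $|M_x|\le\sup_{[0,\be]}|U^\kappa|+x/\be$ we get
\[
\E|e^{i\xi M_x}-1|\le C(1+x)^{1/2}|\xi|^{1/2}.
\]
This justifies the exchange of expectation and principal value in
\begin{equation}\label{eq:flux}
\int vw\theta\d v=\E\int_{-M_x}^\infty v\theta\d v=i\pi\psi_x(0)+\pv\int_\R\psi_x(\xi)\frac{G_x(\xi)}\xi\d\xi.
\end{equation}
By the exponential decay of $\psi_x$ and $\partial_\xi\psi_x$, the right side tends to zero as $x\to\infty$. So it vanishes for all $x$.

\textit{Step 3. Extension to $D_-$.} As $x\to0$, we have $G_x\to G$ pointwise and $\psi_x\to\Psi'/(\Psi-\zeta)$ in $C^1_{\rm loc}$, with $|\psi_x|\le C_\zeta/(1+|\xi|)$. Since $\Psi'(0)=1$, \eqref{eq:flux} yields
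\[
-\frac{i\pi}\zeta+\pv\int_\R\frac{G(\xi)}{\xi}\,\frac{\Psi'(\xi)}{\Psi(\xi)-\zeta}\d\xi=0.
\]
By Cauchy's theorem in $D_-$, the same identity holds with $1/\Psi(\xi)$ in place of $G(\xi)/\xi$. Define $H$ on $\Gamma$ by $H(\Psi(\xi))=G(\xi)/\xi-1/\Psi(\xi)$. It is continuous, also at $0$, and $H(\eta)=O(|\eta|^{-1/(1+2s)})$ at infinity. We have shown that
\[
\int_\Gamma\frac{H(\eta)}{\eta-\zeta}\d\eta=0\qquad\text{for all }\zeta\in D_+.
\]
For $\zeta\in D_-$ put $H(\zeta)=-\frac1{2\pi i}\int_\Gamma\frac{H(\eta)}{\eta-\zeta}\d\eta$. Let $\eta_0\in\Gamma$ and $a>0$. Subtracting the vanishing integral at $\eta_0+ia$ gives
\[
H(\eta_0-ia)=\frac1\pi\int_\Gamma\frac{a\,H(\eta)}{(\eta-\eta_0)^2+a^2}\d\eta.
\]
This kernel has integral one. Its modulus is at most $Ca/(|\eta-\eta_0|^2+a^2)$, because $\Gamma$ is a Lipschitz graph. Hence $H$ is holomorphic in $D_-$, continuous on $\overline{D_-}$, and tends to zero at infinity.

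\textit{Step 4. Gluing.} Since $M_0\ge0$, the function $G$ is bounded and continuous on $\overline{\C_+}$ and holomorphic inside. By \eqref{eq:weld}, the formulas
\[
J(\Phi_+(\xi))=\frac{G(\xi)}\xi\quad(\xi\in\overline{\C_+}\setminus\{0\}),\qquad J(\Phi_-(\eta))=\frac1\eta+H(\eta)\quad(\eta\in\overline{D_-}\setminus\{0\})
\]
define a continuous function $J$ on $\C\setminus\{0\}$ that vanishes at infinity.

Near a real point, the entire function $\Psi$ is conformal and maps the lower side of $\R$ into $D_-$. So $\Phi_-\circ\Psi$ continues $\Phi_+$ to a conformal chart around that point. In this chart $J$ is continuous away from $0$ and holomorphic off $\R$, and $J=1/\xi+O(1)$ near $0$. By Morera's theorem, $J$ is holomorphic in $\C\setminus\{0\}$ with a simple pole at $0$. By Liouville's theorem, $J(\zeta)=c/\zeta$. Evaluating at $\Phi(i)=i$ gives $c=G(i)$.
\end{proof}

Set $\ell(p)=\log|\Phi(ip)|$ for $p>0$ and $u=\log|\Phi|$. The distortion bound for $\Phi$ gives
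\begin{equation}\label{eq:qs}
\ell(1)=0,\qquad|\ell(2p)-\ell(p)|\le C,\qquad|u(\xi)-\ell(|\xi|)|\le C.
\end{equation}

\begin{lemma}\label{lem:W}
Write $W=W_{\nu,\kappa}$. For all $r>0$,
\begin{equation}\label{eq:W}
W(r)\asymp r^{-1}e^{-\ell(1/r)},\qquad\text{and hence}\qquad W(2r)\le CW(r).
\end{equation}
There is $\alpha\in(0,\frac s{1+s}]$ such that, for $0<r\le1$,
\begin{equation}\label{eq:b}
W(r)\le b(r^{1+2s},r)\le CW(r)\le C'r^\alpha.
\end{equation}
\end{lemma}

\begin{proof}
Since $M_0\le\sup_{[0,\be]}|U^\kappa|$, we have $G(i)\asymp1$. Lemma~\ref{lem:liouville} gives $\E e^{-pM_0}=G(ip)\asymp pe^{-\ell(p)}$, and so $G(ip/2)\le CG(ip)$. Clearly $W(r)\le e\,G(i/r)$. Conversely,
\[
G(ip)\le W(m/p)+e^{-m/2}G(ip/2).
\]
For a large constant $m$ the last term can be absorbed, and $W(r)\ge\frac12G(im/r)\ge c\,G(i/r)$. This proves \eqref{eq:W}.

Let $\bar b(r)=b(r^{1+2s},r)$ and $r\le1$. The rescaled process $\bar U_\tau=U^\kappa_{r^{2s}\tau}/r$ is of the same type, with drift $\kappa r^{2s-1}$ of size at most $|\kappa|$. Choose $m$ such that $\sup_{[0,1]}|\bar U|\le m$ with probability at least $1/2$. On this event $T_\kappa(0,(m+1)r)>r^{2s}$, and at time $r^{2s}$ the state $(x,r)$ is componentwise at least $(r^{1+2s},r)$. The Markov property gives $W((m+1)r)\ge\bar b(r)/(2e)$. Hence $\bar b\le CW$.

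For the last bound let $\bar I=\int_0^1\bar U$. The laws of $\bar I$ that can occur form a tight family. Each of them, and each limit point, is a translate of a nondegenerate symmetric infinitely divisible law, and so has support unbounded above. Therefore $\P(\bar I>2)\ge c_0>0$ uniformly. If $\bar I>2$, then $T_\kappa(r^{1+2s},r)<r^{2s}$. With $Y=2+|\bar I|+|\bar U_1|$, the Markov property gives
\[
\bar b(r)\le r^{2s}+\E\big[\bar b(rY);\,\bar I\le2\big].
\]
Since $\E Y^s\le C$, H\"older's inequality yields $\E[Y^\alpha;\bar I\le2]\le1-c_0/2$ for small $\alpha$. So the finite number $m_\eps=\sup_{r\ge\eps}r^{-\alpha}\bar b(r)$ satisfies $m_\eps\le1+(1-c_0/2)m_\eps$. Hence $m_\eps\le2/c_0$ for all $\eps>0$.
\end{proof}

It remains to estimate $\ell$. Let $p\ge e^2$ and $R_p=\{1<|\xi|<p\}$. We consider the energy
\[
\cE(m)=\int_{\Phi(R_p)}|\nabla(m\circ\Phi^{-1})|^2=\int_{R_p}\mathsf a\nabla m\cdot\nabla m.
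\]
By conformal invariance, $\mathsf a=\mathrm{Id}$ in $\C_+$ and $\mathsf a=(\det D\tilde\Psi)\,D\tilde\Psi^{-1}D\tilde\Psi^{-\top}$ in $\C_-$. This matrix is bounded and uniformly elliptic. We say that $m$ has \emph{height} $m_0$ if $|m|\le C$ on $\{|\xi|=1\}$ and $|m-m_0|\le C$ on $\{|\xi|=p\}$. All constants below are independent of $p$.

\begin{lemma}\label{lem:energy}
The function $u$ has height $\ell(p)$, and $\cE(u)=2\pi\ell(p)+O(1)$. If $m\in W^{1,2}(R_p)\cap C(\overline{R_p})$ has height $m_0$, then
\[
\cE(m)\ge2\pi\big(2m_0-\ell(p)\big)-C.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:qs}, $\log|\zeta|$ equals $O(1)$ on the inner boundary curve of $\Phi(R_p)$ and $\ell(p)+O(1)$ on the outer one. Since $\cE(u)=\int_{\Phi(R_p)}|\zeta|^{-2}$, the first claim follows. Write $\zeta=e^{a+i\phi}$. Every ray from the origin contains a segment in $\Phi(R_p)$ that joins the two curves. Its length in $a$ is at most $\ell(p)+C$. For $\tilde m=m\circ\Phi^{-1}$ and almost every such segment,
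\[
\int|\partial_a\tilde m|^2\d a\ge\int(2\partial_a\tilde m-1)\d a\ge2m_0-\ell(p)-C.
\]
Now integrate in $\phi$.
\end{proof}

The following estimate is the reason why curvature does not affect the rate when $s>1/2$.

\begin{proposition}\label{prop:drift}
If $s>1/2$, then $W_{\nu,\kappa}(r)\asymp W_{\nu,0}(r)$ for $0<r\le1$.
\end{proposition}

\begin{proof}
Let the indices $1,2$ refer to the drifts $0$ and $\kappa$, in either order. With $\epsilon=\frac{2s-1}{2s+1}>0$ we have $|B_1'(a)-B_2'(a)|\le C(1+|a|)^{-\epsilon}$ on $\R$. Hence
\[
|\mathsf a_1-\mathsf a_2|(\xi)\le C(1+|\Re\xi|)^{-\epsilon}\,\1_{\C_-}(\xi).
\]
Let $E_R=\C_-\cap\{R<|\xi|<2R\}$ with $R\ge1$. By \eqref{eq:qs}, $\Phi_2(E_R)$ lies in an annulus of bounded modulus, so $\int_{E_R}|\nabla u_2|^2\le C$.

Now let $R\ge4$ and $\xi\in E_R$ with $|\Re\xi|\le\sqrt R$. Then $B_{R/2}(\xi)\subset\C_-$. In this disc $u_2$ has bounded oscillation. It is the composition of the harmonic function $\log|\Phi_{2,-}|$ with $\tilde\Psi_2$, and $R^{-2s}\tilde\Psi_2$ is uniformly bi-Lipschitz there. So $|\nabla u_2(\xi)|\le C/R$. Such points fill an area of at most $CR^{3/2}$. Altogether,
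\[
\int_{E_R}|\mathsf a_1-\mathsf a_2|\,|\nabla u_2|^2\le CR^{-\epsilon/2}+CR^{-1/2}.
\]
Summing over dyadic $R$ gives $\cE_1(u_2)\le\cE_2(u_2)+C$. By Lemma~\ref{lem:energy},
\[
2\pi\big(2\ell_2(p)-\ell_1(p)\big)-C\le\cE_1(u_2)\le2\pi\ell_2(p)+C,
\]
that is, $\ell_2(p)\le\ell_1(p)+C$. We exchange the indices and use \eqref{eq:W}.
\end{proof}

\begin{proposition}\label{prop:rate}
For $0<r<1$,
\[
c\,\cD_\nu(r)-C\le\log\frac{W_{\nu,0}(r)}{r^{s/(1+s)}}\le C\,\cD_\nu(r)+C.
\]
\end{proposition}

\begin{proof}
We may assume $p=1/r\ge e^2$. Here $\Psi$ is real and odd. Let
\[
\alpha_+=\frac{1+2s}{1+s},\qquad\alpha_-=\frac1{1+s},\qquad\text{so that}\qquad\alpha_++\alpha_-=2,\quad\alpha_+=(1+2s)\alpha_-.
\]
By \eqref{eq:W}, the quantity to be estimated is $\Delta+O(1)$, where $\Delta=\alpha_+\log p-\ell(p)$. Let
\[
h(a)=\log\Psi(e^a)-(1+2s)a=h_\nu(a)+\log\big(1+e^{-2sa-h_\nu(a)}\big),\qquad a\ge0,
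\]
and let $\cD$ be the integral $\cD_\nu(r)$ with $h$ in place of $h_\nu$. Since $(h-h_\nu)'=O(e^{-2sa})$, we have $|\cD^{1/2}-\cD_\nu(r)^{1/2}|\le C$. So it suffices to prove $c\cD-C\le\Delta\le C\cD+C$.

\textit{Step 1.} Define $k=\alpha_+\log|\xi|$ in $\C_+$ and $k=\alpha_-\log|\tilde\Psi(\xi)|$ in $\C_-$. This function has height $\alpha_+\log p$. Across $\R$, its lower limit exceeds its upper limit by $\alpha_-h(\log|\xi|)$. Energies that involve $k$ are taken over $R_p\setminus\R$.

Let $m$ have height $m_0$, and let it be of class $W^{1,2}$ and continuous up to the boundary in each half of $R_p$. By conformal invariance and Stokes' formula, the bilinear form of $\cE$ satisfies
\[
\cE(m,k)=\alpha_+\oint_{\partial(R_p\cap\C_+)}m\d\arg\xi+\alpha_-\oint_{\partial(R_p\cap\C_-)}m\d\arg\tilde\Psi=2\pi m_0+O(1).
\]
Indeed, the arguments are constant on the real segments. On each half circle they change by $\pi$ and have bounded total variation. Applying this to $m$ and to $k$ itself, we obtain
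\begin{equation}\label{eq:expand}
\cE(m-k)=\cE(m)-4\pi m_0+2\pi\alpha_+\log p+O(1).
\end{equation}

\textit{Step 2.} For $m=u$, Lemma~\ref{lem:energy} and \eqref{eq:expand} give $\cE(u-k)=2\pi\Delta+O(1)$. In the coordinates $\xi=e^{a+i\phi}$, the halves of $R_p$ become $(0,\log p)\times(0,\pi)$ and $(0,\log p)\times(-\pi,0)$, and $\cE$ is comparable to the Dirichlet integral. The two traces of $u-k$ on $\{\phi=0\}$ differ by $\alpha_-h$. We apply the $H^{1/2}$ trace inequality on overlapping subrectangles of length $2$ and sum. This gives $\cD\le C\,\cE(u-k)\le C\Delta+C$.

\textit{Step 3.} For $0<\phi<\pi$, let $\tilde h(a,\phi)$ be the mean of $h$ over $(a,a+y)$, where $y=\frac12\sin\phi$. It is bounded and Lipschitz, and it equals $h$ for $\phi\in\{0,\pi\}$. Moreover,
\[
|\partial_a\tilde h|^2=\frac{|h(a+y)-h(a)|^2}{y^2},\qquad|\partial_\phi\tilde h|^2\le\frac1{y^3}\int_0^y|h(a+y)-h(a+y-y')|^2\d y'.
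\]
Integrating over $(0,\log p)\times(0,\pi)$ bounds its Dirichlet integral by $C\cD+C$. (For $y$ away from $0$, we use that the square integral of $h(\cdot+y)-h$ is at most $C\cD+C$, by the triangle inequality and averaging over an intermediate point.) The function $m=k+\alpha_-\tilde h\1_{\C_+}$ is continuous across $\R$ and has height $\alpha_+\log p$. By \eqref{eq:expand} and Lemma~\ref{lem:energy},
\[
C\cD+C\ge\cE(m-k)\ge\cE(m)-2\pi\alpha_+\log p-C\ge2\pi\Delta-C.\qedhere
\]
\end{proof}

\section{Boundary estimate via comparison of exit times}\label{sec:upper}

In this section and the next, $f$ is a weak solution in $Q_2(z_0)$, and $N\ge1$ is an upper bound for $(1+|v_0|)^2/r_\Omega$. Let $z_1=(t_1,x_1,v_1)\in\Sigma_0\cap Q_{3/2}(z_0)$ and $\nu=-n(x_1)$. We describe the geometry near $z_1$ by numbers $\eps>0$ and $\kappa_-\le\kappa_+$ such that
\begin{equation}\label{eq:taylor}
\frac{\kappa_-\tau^2}2\le\delta(x)-\tau w\cdot\nabla\delta(x)-\delta(x-\tau w)\le\frac{\kappa_+\tau^2}2
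\end{equation}
whenever $|x-x_1|\le\eps(1+|v_0|)$, $|w-v_1|\le2\eps$ and $0\le\tau\le\eps$. We take $\eps$ so small, depending on $N$, that these points lie in $B_{r_\Omega/2}(x_1)$. By Taylor's formula, \eqref{eq:taylor} always holds with $\kappa_\pm=\pm CN$. In a half space it holds with $\kappa_\pm=0$.

We consider paths that start in $Q_r^\Omega(z_1)$, where $r\le r_\eps:=\min\{\eps,(\eps/3)^{1/(2s)}\}$, and stop them at
\[
\sigma=\eps\wedge\inf\{\tau:|U_\tau|\ge\eps\}.
\]
If $\eps$ is small in terms of $s$, they stay in $Q_{7/4}(z_0)$ before time $\sigma$, so \eqref{eq:repr} is available when $g=0$. For $\tau\le\sigma$ we have $X_\tau=x-\tau w$ with $w=v+I_\tau/\tau$, and \eqref{eq:taylor} applies.

For any stopping time $S$, the event $\sigma\le S$ implies $S\wedge\sigma=\eps$ or $|U_{S\wedge\sigma}|\ge\eps$. By Lemma~\ref{lem:process}(i),
\begin{equation}\label{eq:stop}
\P(\sigma\le S)\le C_\eps\,\E[S\wedge\sigma],\qquad\text{and so}\qquad\E[S\wedge1]\le C_\eps\,\E[S\wedge\sigma].
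\end{equation}

\begin{proposition}\label{prop:decay}
Let $g=0$, $\|f\|_{L^\infty}+\|F\|_{L^\infty}\le1$ and $0<r\le1$.
\begin{enumerate}
\item[(i)] If $s\ge1/2$, then $|f|\le CW_{\nu,\kappa_-}(r)$ in $Q_r(z_1)$, with $C$ depending also on $\eps$, $N$ and a bound for $|\kappa_-|$.
\item[(ii)] If $\Omega$ is convex, then $|f|\le CW_{\nu,0}(r)$ in $Q_r(z_1)$, with $C=C(d,s,\lambda,\Lambda)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:W} we may assume that $r$ is small. Let $z\in Q_r^\Omega(z_1)$. From \eqref{eq:repr} and \eqref{eq:stop},
\[
|f(z)|\le\P(\sigma<T)+\E[T\wedge\sigma]\le C_\eps\,\E[T\wedge\sigma].
\]
Since $v_1\cdot\nu=0$, we have
\[
|v\cdot\nu|\le r,\qquad|(x-x_1)\cdot\nu|\le r^{1+2s},\qquad|x-x_1|\le3r^{2s}(1+|v_0|).
\]

(i) Using $2s\ge1$, we obtain for $|w-v_1|\le2\eps$
\[
\delta(x)\le r^{1+2s}+CNr^{4s}\le CNr^{1+2s},\qquad|w|\,|\nabla\delta(x)-\nu|\le CNr^{2s}\le CNr.
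\]
So for $\tau<T\wedge\sigma$, \eqref{eq:taylor} gives
\[
0<\delta(X_\tau)\le C_1r^{1+2s}+C_1r\tau-I_\tau\cdot\nu-\tfrac12\kappa_-\tau^2=C_1r^{1+2s}+C_1r\tau-I^{\kappa_-}_\tau,
\]
with $C_1=CN$. Hence $T\wedge\sigma\le T_{\kappa_-}(C_1r^{1+2s},C_1r)\wedge1$. By Lemma~\ref{lem:W}, the expectation of the right side is at most $CW_{\nu,\kappa_-}(r)$.

(ii) Here \eqref{eq:taylor} is not needed, and we let $\eps$ depend on $s$ only. By convexity, $0<(X_\tau-x_1)\cdot\nu\le r^{1+2s}+r\tau-I_\tau\cdot\nu$ for $\tau<T$. So $T\le T_0(r^{1+2s},r)$, and we conclude in the same way.
\end{proof}

Next we show that decay at the grazing set is all that is needed.

\begin{proposition}\label{prop:holder}
Let $s\ge1/2$ or let $\Omega$ be convex. Let $g=0$, $\|f\|_{L^\infty}+\|F\|_{L^\infty}\le1$, $0<\gamma<\min\{1,2s\}$ and $0<R\le1$. Assume that
\begin{equation}\label{eq:decay}
|f(z)|\le C_0\|z_1^{-1}\circ z\|^\gamma\qquad\text{for all }z\in\R^{1+2d},\ z_1\in\Sigma_0\cap Q_{3R/2}(z_0).
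\end{equation}
Then $[f]_{C^\gamma(Q_R^\Omega(z_0))}\le C$, with $C$ depending also on $\gamma$, $R$, $C_0$ and, if $\Omega$ is not convex, on $N$.
\end{proposition}

\begin{proof}
Choose $r_0=r_0(s,R)\le1$ such that $Q_{2r_0}(z)\subset Q_{3R/2}(z_0)$ for all $z\in Q_R(z_0)$. Fix $z=(t,x,v)\in Q_R^\Omega(z_0)$, and let $\rho\in(0,r_0]$ be the largest radius with $Q_\rho(z)\cap\Sigma_0=\emptyset$. Then
\begin{equation}\label{eq:tail}
|f(z')|\le C\big(\rho+\|z^{-1}\circ z'\|\big)^\gamma\qquad\text{for all }z'.
\end{equation}
This is clear if $\rho=r_0$. Otherwise it follows from \eqref{eq:decay} at a point of $\Sigma_0\cap Q_{2\rho}(z)$. Let $Q=Q_{c_1\rho}(z)$, with $c_1\le1/2$ to be chosen.

\textit{Claim.} A path that starts in $Q\cap\{x\in\Omega\}$ satisfies $X_\tau\notin\Omega$ for $T\le\tau\le\sigma_Q$.

Suppose that $T<\sigma_Q$, and let $n=n(X_T)$. Since $Q_\rho(z)$ misses $\Sigma_0$, no velocity in $B_\rho(v)$ is orthogonal to $n$. That is, $|v\cdot n|\ge\rho$. Also $V_{T-}\cdot n\le0$ and $|V_{T-}-v|\le\rho/2$, so $v\cdot n\le-\rho$. For $T<\tau\le\sigma_Q$ it follows that
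\[
(X_\tau-X_T)\cdot n=-\int_T^\tau V\cdot n\ge\frac\rho2(\tau-T).
\]
This proves the claim for convex $\Omega$, with $c_1=1/2$. If $s\ge1/2$, then $\tau-T\le2(c_1\rho)^{2s}\le2c_1\rho$, and so
\[
\frac{|X_\tau-X_T|^2}{2r_\Omega}\le CN(\tau-T)^2\le CNc_1\rho\,(\tau-T)<(X_\tau-X_T)\cdot n
\]
for $c_1=c/N$. Thus $X_\tau$ lies in the exterior ball at $X_T$, and the claim follows.

Since $f$ and $F$ vanish for $x\notin\Omega$, the claim and \eqref{eq:repr} show that $f$ coincides in $Q\cap\{x\in\Omega\}$ with
\[
u=\E\Big[f(Z_{\sigma_Q})+\int_0^{\sigma_Q}F(Z_\tau)\d\tau\Big].
\]
This function is defined in all of $Q$. It involves only values $f(t',x',v')$ with $(t',x',v)\in\overline Q$, and these are bounded by $C(\rho+|v'-v|)^\gamma$ due to \eqref{eq:tail}. We set all other exterior values to zero, rescale $Q$ to $Q_1$ and divide by $C\rho^\gamma$. As $\rho^{2s}\le\rho^\gamma$, Lemma~\ref{lem:interior} applies and gives
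\[
|f(z)-f(z')|\le C\|z^{-1}\circ z'\|^\gamma\qquad\text{for }z'\in Q^\Omega_{c_1\rho/4}(z).
\]
For $z'\notin Q_{c_1\rho/4}(z)$, the same bound follows from \eqref{eq:tail}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}(i) and (ii)]
\textit{Step 1.} Let $g=0$. We use Proposition~\ref{prop:decay}, with $\kappa_-=-CN$ if $\Omega$ is not convex. In case (i), \eqref{eq:b} gives \eqref{eq:decay} with $\gamma=\alpha$ and $R=1$. In case (ii), Propositions~\ref{prop:drift} and~\ref{prop:rate} give it with $\gamma=s/(1+s)$. Proposition~\ref{prop:holder} then yields \eqref{eq:estimate}.

This estimate is stable under the dilations $S_R$ with $R\le1$. They preserve convexity and translate $h_\nu$ to the left, so they do not increase $\cD_\nu(0)$. They replace $(1+|v_0|)^2/r_\Omega$ by $R^{2s-1}(R+|v_0|)^2/r_\Omega$, which is at most $N$ if $s\ge1/2$. Therefore a solution with zero in-flow in $Q_{2R}(z)$, where $z\in Q_1(z_0)$, satisfies
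\begin{equation}\label{eq:scaled}
R^\gamma[f]_{C^\gamma(Q^\Omega_R(z))}\le C\big(\|f\|_{L^\infty}+R^{2s}\|F\|_{L^\infty}\big).
\end{equation}

\textit{Step 2.} Let now $\|f\|_{L^\infty}+\|F\|_{L^\infty}+\|g\|_{C^\beta}\le1$ and $R_j=2^{-j}$. Fix $\chi\in C_c^\infty(Q_1)$ with integral one, and set
\[
g^{(j)}(z)=\int g(z\circ S_{R_j}z')\chi(z')\d z',\qquad g_0=g^{(0)},\qquad g_j=g^{(j)}-g^{(j-1)}.
\]
Then $g=\sum_jg_j$ uniformly. For every $z$, the function $z'\mapsto g_j(z\circ S_{R_j}z')$ and its derivatives up to order two are bounded by $CR_j^\beta$ in $Q_1$. By \eqref{eq:K}, $|\cL g_j|\le CR_j^{\beta-2s}$.

Lemma~\ref{lem:exist} provides a solution $f_j$ in $\{|t-t_0|<8\}$ with in-flow $g_j$, zero source, and $|f_j|\le CR_j^\beta$. The function $f_j-g_j\1_{\{x\in\Omega\}}$ has zero in-flow and source $-\cL g_j$. We apply \eqref{eq:scaled} to it with $R=R_j$, and we use the supremum bound for points at distance at least $R_j$. This gives
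\[
[f_j]_{C^\gamma(Q_1^\Omega(z_0))}\le CR_j^{\beta-\gamma},
\]
which is summable. Finally, $f-\sum_jf_j$ is a solution in $Q_2(z_0)$ with zero in-flow and source $F$, so Step 1 applies to it.
\end{proof}

\section{Hopf-type lemma}\label{sec:hopf}

The other inequality in \eqref{eq:taylor} gives the lower bound. Let $g=0$, $f\ge0$ and $F\ge1$. For $r\le r_\eps$ we start the path at
\[
z^r=\big(t_1,\ x_1+\tfrac12r^{1+2s}\nu,\ v_1-\tfrac12r\nu\big)\in Q^\Omega_r(z_1).
\]
At this point $\nabla\delta=\nu$. So \eqref{eq:repr} and \eqref{eq:taylor} give, for every $s\in(0,1)$,
\begin{equation}\label{eq:lower}
f(z^r)\ge\E[T\wedge\sigma],\qquad\delta(X_\tau)>\tfrac12r\tau-I_\tau\cdot\nu-\tfrac12\kappa_+\tau^2\quad\text{for }\tau\le\sigma.
\end{equation}

\begin{proposition}\label{prop:hopf}
Let $g=0$, $f\ge0$ and $F\ge1$. If $s\ge1/2$ or $\kappa_+=0$, then
\[
\sup_{Q_r^\Omega(z_1)}f\ge c\,W_{\nu,\kappa_+}(r)\qquad\text{for }0<r\le1,
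\]
with $c>0$ depending also on $\eps$ and a bound for $|\kappa_+|$.
\end{proposition}

\begin{proof}
By monotonicity and \eqref{eq:W}, we may assume $r\le r_\eps$. Let $S=T_{\kappa_+}(0,r/2)$. By \eqref{eq:lower}, $T\wedge\sigma\ge S\wedge\sigma$. Now \eqref{eq:stop} and \eqref{eq:W} give
\[
f(z^r)\ge\E[S\wedge\sigma]\ge c\,\E[S\wedge1]\ge c\,W_{\nu,\kappa_+}(r/2)\ge c\,W_{\nu,\kappa_+}(r).\qedhere
\]
\end{proof}

To pass from lower bounds to a lack of regularity, we use the following observation. If $g=0$, then $f$ tends to zero on $\Sigma_-$ by Proposition~\ref{prop:repr}, and $\Sigma_-$ accumulates at every point $z_1\in\Sigma_0$. Hence, for small $r$,
\begin{equation}\label{eq:osc}
\sup_{Q_r^\Omega(z_1)}|f|\le\operatorname*{osc}_{Q_r^\Omega(z_1)}f\le Cr^\gamma[f]_{C^\gamma(Q_r^\Omega(z_1))}.
\end{equation}

\begin{proof}[End of the proof of Theorem~\ref{thm:general}]
For (iii) we take $z_1=z_0$, with $\kappa_\pm=\pm CN$ if $s>1/2$ and $\kappa_\pm=0$ in a half space. By Propositions~\ref{prop:decay}, \ref{prop:hopf} and~\ref{prop:drift}, $\sup_{Q^\Omega_r(z_0)}f$ is comparable to $W_{\nu,0}(r)$. Proposition~\ref{prop:rate} gives the claim. The constant in the lower bound depends only on $d,s,\lambda,\Lambda$ and $N$.

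In the last statement, sufficiency of \eqref{eq:D} is part (ii). For necessity, let $f\ge0$ be the solution from Lemma~\ref{lem:exist} in $\{|t|<8\}$ with $F=1$ and $g=0$. Suppose that it is locally $C^{s/(1+s)}$ up to the boundary. By \eqref{eq:osc} and compactness, $\sup_{Q_r^\Omega(z_1)}f\le Cr^{s/(1+s)}$ uniformly for $z_1\in\{0\}\times\partial\Omega\times\{0\}$. Every unit vector is an inner normal of the bounded domain $\Omega$. So (iii) bounds $\cD_\nu(r)$ uniformly in $\nu$ and $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
For stable operators $\cD_\nu\equiv0$. Apply Theorem~\ref{thm:general}(ii) and (iii).
\end{proof}

\begin{example}\label{ex:log}
Let $K(\mathrm{d}y)=(2+\cos\log|y|)|y|^{-d-2s}\d y$. For $0<\Re q<2$ we have, in terms of Euler's gamma function,
\[
\int_{\R^d}\frac{1-\cos y\cdot\xi}{|y|^{d+q}}\d y=c_q|\xi|^q,\qquad c_q=-\frac{\pi^{d/2}\,\Gamma(-q/2)}{2^q\,\Gamma((d+q)/2)}\ne0.
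\]
Hence $\cA(\xi)=2c_{2s}|\xi|^{2s}+\Re(c_{2s+i}|\xi|^{2s+i})$, and
\[
h_\nu(a)=\log\Big(\frac{2c_{2s}}{1+2s}+\Re\frac{c_{2s+i}\,e^{ia}}{1+2s+i}\Big)
\]
is periodic and not constant. Thus $\cD_\nu(r)\ge c\log(1/r)-C$. By \eqref{eq:osc}, there is $\gamma<s/(1+s)$ such that the solutions in Theorem~\ref{thm:general}(iii) are not $C^\gamma$ near $z_0$.
\end{example}

\section{The influence of curvature}\label{sec:curv}

For $s=1/2$, a stable process with drift is still self-similar, and we can take its exponent from the literature. We use \cite[Theorem A]{PrSi15} in the following special case. Let $Y$ be a Cauchy process with linear drift, $Y_0=0$, and let $q=\P(Y_1\ge0)\in(0,1)$. Then
\begin{equation}\label{eq:PS}
\P\Big(\int_0^\tau Y\le\tau\ \text{ for all }\tau\le t\Big)\asymp t^{-\frac q{2-q}}\qquad\text{for }t\ge1,
\end{equation}
with constants depending on the process.

\begin{proof}[Proof of Theorem~\ref{thm:curv}]
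The function $\delta$ is $C^2$ near $\partial\Omega$. So, given $\eta>0$, there are $\eps,R>0$ such that \eqref{eq:taylor} holds with $\kappa_\pm=\kappa(z_0)\pm\eta$ at all points $z_1\in\Sigma_0\cap Q_{3R/2}(z_0)$.

(i) Let $m\in\R$ and $\kappa=m\cA(\nu)$. Then $U^\kappa$ has the law of $\cA(\nu)Y$, where $Y$ has symbol $|\xi|-im\xi$. For this process $q=\frac12+\frac1\pi\arctan m$, and the exponent in \eqref{eq:PS} is
\[
\gamma_m=\frac{\pi+2\arctan m}{3\pi-2\arctan m}\in(0,1).
\]
By self-similarity, \eqref{eq:PS} and $\E\,\be^{-\gamma_m}<\infty$,
\[
W_{\nu,m\cA(\nu)}(r)\asymp\E\min\{1,(r/\be)^{\gamma_m}\}\asymp r^{\gamma_m}\qquad\text{for }0<r\le1.
\]
The constants depend on $m$, but not on $\nu$.

Let $m_-<\kappa(z_0)/\cA(n(x_0))<m_+$. Since $\cA$ is continuous, we can choose $\eps$ and $R$ such that \eqref{eq:taylor} holds with $\kappa_\pm=m_\pm\cA(\nu)$ at all $z_1\in\Sigma_0\cap Q_{3R/2}(z_0)$. Propositions~\ref{prop:decay} and~\ref{prop:holder} give $f\in C^{\gamma_{m_-}}(Q^\Omega_R(z_0))$. If $f\ge0$ and $F\ge1$, Proposition~\ref{prop:hopf} gives $\sup_{Q_r^\Omega(z_0)}f\ge cr^{\gamma_{m_+}}$. By \eqref{eq:osc}, $f$ is then not $C^\gamma$ near $z_0$ for any $\gamma>\gamma_{m_+}$. Both $\gamma_{m_\pm}$ can be taken arbitrarily close to $\gamma(z_0)$.

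(ii) Take $z_1=z_0$ and $\kappa_+=\kappa(z_0)/2<0$. Let $\tau_0>0$ satisfy $(1+|\kappa_+|)\tau_0<\eps$. Lemma~\ref{lem:process}(i), applied on dyadic time intervals, gives
\[
\P\big(|U_\tau|>|\kappa_+|\tau\text{ for some }\tau\le\tau_0\big)\le C|\kappa_+|^{-2s}\sum_{j\ge0}(2^{-j}\tau_0)^{1-2s}.
\]
Since $s<1/2$, this is at most $1/2$ for small $\tau_0$. On the complementary event, $\sigma\ge\tau_0$ and $|I_\tau|\le\frac12|\kappa_+|\tau^2$ for $\tau\le\tau_0$. By \eqref{eq:lower}, $T\ge\tau_0$ on this event. Hence $f(z^r)\ge\tau_0/2$ for all $r\le r_\eps$. By \eqref{eq:osc}, the oscillation of $f$ over $Q^\Omega_r(z_0)$ does not tend to zero as $r\to0$.
\end{proof}

\end{document}
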